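# Family Floer mirror space for compact Calabi–Yau hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Yuan's non-archimedean form of the SYZ conjecture, with singular fibers and all quantum corrections, for anticanonical hypersurfaces in smooth projective toric varieties with nef anticanonical class. The dual space is Batyrev's mirror. In particular, the mirror quintic is SYZ mirror to the quintic threefold. No wall-crossing map is computed. Homogeneous coordinates on the mirror come from the disk potential of the universal hypersurface, and a maximum principle forces the equation they satisfy.

## 1 Introduction

There are two classical prescriptions for the mirror of a compact Calabi–Yau manifold $X$. The one of Greene–Plesser [GP] and Batyrev [Ba] applies to toric hypersurfaces and replaces a reflexive polytope by its dual. The one of Strominger–Yau–Zaslow [SYZ] is intrinsic: fiber $X$ by Lagrangian tori, dualize the tori, and correct the result by holomorphic disks. A basic test of the SYZ proposal is whether the second prescription reproduces the first.

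Yuan made the question precise over the Novikov field $\Lambda=\mathbb C((T^{\mathbb R}))$. We denote its valuation by $\mathsf v$ and put $\Lambda_+=\{\mathsf v>0\}$. Including the T-duality condition (iii), his conjecture reads as follows.

**Conjecture I** ([Y1]). *For a Calabi–Yau manifold $X$ there are a topological manifold $B$, a Lagrangian fibration $\pi:X\to B$ with graded fibers, and a tropically continuous surjection $f:\mathscr Y\to B$ from a $\Lambda$-analytic space, such that:*

*(i) $\pi$ and $f$ have the same singular locus $\Delta$;*

*(ii) their restrictions $\pi_0,f_0$ over $B_0=B\setminus\Delta$ induce the same integral affine structure;*

*(iii) $f_0$ is isomorphic to the family Floer dual $\pi_0^\vee:X_0^\vee\to B_0$ of $\pi_0$.*

If $\mathscr Y$ embeds in the analytification of a variety $Y$ of the same dimension, $Y$ is called *SYZ mirror* to $X$.

As in [So], a Lagrangian fibration is a continuous surjection each of whose fibers has a dense open subset that is a Lagrangian submanifold. It is singular where it is not a smooth Lagrangian torus bundle. The map $f$ is singular where it is not an *affinoid torus fibration*, that is, locally isomorphic to $\mathrm{trop}:(\mathbb G_m^n)^{\rm an}\to\mathbb R^n$. It is *tropically continuous* if it is locally a continuous function of the valuations of finitely many invertible functions.

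### 1.1 Main result

Let $N,M$ be dual lattices of rank $n+1\ge3$. Let $V$ be a smooth projective toric variety with $-K_V$ nef, with primitive rays $v_1,\dots,v_r\in N$ and toric divisors $D_i$. A Kähler class $2\pi\sum\lambda_i[D_i]$ has moment polytope
$$P=\{q\in M_{\mathbb R}:\ \ell_i(q):=\langle q,v_i\rangle+\lambda_i\ge0\ \text{ for all } i\}.$$
The polytope $Q=\{m:\langle m,v_i\rangle\ge-1\text{ for all }i\}$ is reflexive. Let $A$ be its set of nonzero lattice points. Choose a projective simplicial fan $\check\Sigma$ that refines the fan over the faces of $Q$ and has $A$ as its set of ray generators [Ba]. For $c_i\in\Lambda$ with $\mathsf v(c_i)=\lambda_i$, let $Y_c$ be the closure of
$$\Big\{\sum_{i=1}^r c_i\,x^{v_i}=1\Big\}\subset\operatorname{Spec}\Lambda[N]$$
in the toric variety of $\check\Sigma$. This is Batyrev's mirror. The equation is nondegenerate because its valuations induce a unimodular triangulation, so $Y_c$ is smooth when $n\le3$ [Ba].

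**Theorem 1.1.** *Let $X\subset V$ be a smooth anticanonical hypersurface, with any Kähler form in the class $2\pi\sum\lambda_i[D_i]|_X$. There are $c_i\in\pm T^{\lambda_i}(1+\Lambda_+)$ such that Conjecture I holds for $X$ with $B=\partial P\cong S^n$ and $\mathscr Y=Y_c^{\rm an}$. Thus Batyrev's mirror $Y_c$ is SYZ mirror to $X$.*

Taking $V=\mathbb P^4$ gives the following.

**Corollary 1.2.** *Let $X$ be a smooth quintic threefold with any Kähler form, and let $2\pi\lambda$ be the area of a line. For some $c\in\pm T^\lambda(1+\Lambda_+)$, the mirror quintic, a smooth projective model of*
$$x_1+x_2+x_3+x_4+\frac{c}{x_1x_2x_3x_4}=1,$$
*is SYZ mirror to $X$.*

*Remark 1.3.* Our fibers are graded, as Conjecture I requires, but we do not claim that they are special. We determine the $c_i$ only to leading order, and do not compare them with the classical mirror map. The discriminant $\Delta$ is of amoeba type (compare [Jo, Ru]). The natural dual map $f^\flat$ is adapted to a spine $\Gamma\subset\Delta$, and we perturb it over $\Delta$ so that (i) holds literally. This does not affect $f_0$.

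### 1.2 Relation to the literature

The family Floer program is due to Fukaya and was developed in [Fu, Tu, Ab2, Y2]. Conjecture I was proved for toric Calabi–Yau manifolds in [Y1], where all gluing maps can be written down. The method has since been applied to the conifold [Y4] and to $Gr(2,4)$ [YY]. We know of no earlier identification of the family Floer mirror of a compact Calabi–Yau threefold with holonomy $SU(3)$.

Torus fibrations of compact hypersurfaces and their topological duals were studied by Zharkov, Ruan and Gross [Zh, Ru, Gr]. Our $\pi$ is a variant of Ruan's gradient flow, with cut-offs in the manner of [Mi, Ab1]. Affinoid torus fibrations were introduced in [KS], and were constructed on hypersurfaces by Pille-Schneider and Yamamoto [PS, Ya]. Our $f^\flat$ is a variant of their tropical contractions. These constructions do not count holomorphic disks, and the main content of Theorem 1.1 is condition (iii).

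The metric SYZ theorem [BL, Li] gives special Lagrangian tori on a set of nearly full measure, but no corrected dual. Homological mirror symmetry for hypersurfaces [Sh, GHHPS] starts from the known mirror. Groman [Gm] and Bai–Haney [BH] construct mirrors from closed-string Floer theory. That sections of a degeneration should give coordinates on its mirror is familiar from [GS]. The use of a superpotential to control gluing goes back to Auroux [Au] and is central in [Y1].

### 1.3 Outline of the construction

Sections 2 and 3 construct $\pi$ and $f$ and prove (i) and (ii). Section 4 states the results on family Floer theory that we use.

In Section 5 we vary the coefficients $\tau_m$, $m\in A$, of the equation of $X$. As the $\tau_m$ run over unit circles, a fiber of $\pi$ sweeps out a Lagrangian torus in the total space. Its disk potential is a sum of terms $W_m$, which count disks meeting $\{\tau_m=0\}$. Each $W_m$ is a section of a line bundle on part of $X_0^\vee$. The torus action on $V$ trivializes certain products of these bundles, so $\prod_mW_m^{\langle m,v\rangle}$ defines a meromorphic function $x^v$ for each $v\in N$. Only the leading terms of the $W_m$ are needed.

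In Section 6 we extend the $x^v$ to all of $X_0^\vee$, derive the equation $\sum c_ix^{v_i}=1$, and prove (iii).

## 2 A side: the Lagrangian fibration

### 2.1 Toric notation

Let $\mathbb T=N_{\mathbb R}/2\pi N$. On $\mathbb C^r$ write $z_i=\sqrt{2\ell_i}\,e^{\sqrt{-1}\theta_i}$. We realize $(V,\omega)$ as the reduction of $\sum d\ell_i\wedge d\theta_i$ by the kernel of $(S^1)^r\to\mathbb T$, at the level where $\ell_i=\ell_i(q)$ for some $q\in P$. By Moser's theorem it suffices to treat one smooth hypersurface with this form.

Let $\mu:V\to P$ be the moment map and $O_q=\mu^{-1}(q)$. If $I\ne\emptyset$ indexes a cone of $V$, let $P_I$ be the corresponding face, $P_I^\circ$ its relative interior, and $D_I^\circ=\mu^{-1}(P_I^\circ)$. Put
$$B=\partial P,\qquad D=\bigcup D_i,\qquad \Pi=\bigcup_{|I|=2}P_I .$$
Near $O_{q_0}$, a primitive of $\omega$ is $\vartheta=\sum(\ell_i-\ell_i(q_0))\,d\theta_i$.

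For $m\in A$ let $e_i(m)=\langle m,v_i\rangle+1\ge0$, and let $A_I=\{m:e_i(m)=0\text{ for }i\in I\}$. Since $-K_V$ is nef, $A_I$ is nonempty. It is a single point if $P_I$ is a vertex. Fix a strictly convex piecewise linear function $\nu$ on $\check\Sigma$ and a large number $R$, and set
$$s_0=\prod z_i,\qquad s_m=e^{-R\nu(m)}\prod z_i^{e_i(m)},\qquad F_\tau=\sum_{m\in A}\tau_ms_m,\qquad F=F_{(1,\dots,1)} .$$
We say that $m$ *dominates* where $|s_m|>2\sum_{m'\ne m}|s_{m'}|$.

**Lemma 2.1.** *For large $R$ the following hold.*

*(a) At each point of $D$, the $m$ with $|s_m|\ge\frac14\max_{m'}|s_{m'}|$ generate a cone of $\check\Sigma$.*

*(b) If all $|\tau_m|$ are close to $1$, the functions $z_i\partial_iF_\tau$ have no common zero over $D$.*

*(c) Each $m\in A_I$ dominates over some point of $P_I^\circ$.*

*Proof.* On $D_I^\circ$ only the $m\in A_I$ survive. Up to a common summand, $\log|s_m|=R(\langle m,\xi\rangle-\nu(m))$, where $\xi$ ranges over $N_{\mathbb R}$. Small perturbations of $\nu$ induce the same triangulation of $A_I$. So there is $\delta>0$, independent of $R$, such that the $m$ with $|s_m|\ge e^{-\delta R}\max|s_{m'}|$ generate a cone. This gives (a). The vectors $(e_i(m))_i$ for these $m$ are linearly independent and the other terms are negligible, which gives (b). Finally, every $m\in A_I$ is a vertex of the triangulation, which gives (c). ∎

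For each face $P_I$ that is a vertex or has codimension two, and each $m\in A_I$, fix a point of $P_I^\circ$ where $m$ dominates. Call it a *gate of type $m$*. Join each gate by segments to the barycenters of the facets containing it. The resulting connected graph $\mathcal G\subset B$ meets $\Pi$ only at the gates.

### 2.2 The discriminant

Choose a small $\epsilon>0$, with $2\epsilon$ below all nonzero values of the $\ell_i$ at gates. Let $\chi$ be smooth and nondecreasing, zero exactly on $[0,\epsilon]$, and equal to $1$ on $[2\epsilon,\infty)$. Put
$$w_i=\chi(\ell_i)z_i,\qquad h(\ell)=\chi(\ell)\sqrt{2\ell},\qquad \hat s_m=s_m(w),\qquad \hat F=F(w).$$
We also use $\chi_u=u+(1-u)\chi$ and the corresponding $h_u$, for $u\in[0,1]$. By Lemma 2.1(b) and compactness, for small $\epsilon$ there is $c_0>0$ such that, for every $\chi_u$ and at every point near $D$,
$$\text{some } i \text{ satisfies } \ell_i\ge2\epsilon \text{ and } |w_i\,\partial_iF(w)|\ge c_0. \tag{2.1}$$

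Define
$$Z=D\cap\{\hat F=0\},\qquad \Delta=\Pi\cap\mu(Z),\qquad B_0=B\setminus\Delta .$$
Let $U_m\subset P$ be the set of $q$ such that $\hat F$ and $\hat s_m$ have no zero on $O_q$ and $\hat F/\hat s_m:O_q\to\mathbb C^*$ is null-homotopic. These sets are open and disjoint. We call $C_m=U_m\cap\Pi$ a *chamber*. It contains the gates of type $m$.

We use the following facts about a nonzero Laurent polynomial [FPT, PR]. The mean of its log-modulus over compact tori, called the Ronkin function, is convex in the logarithmic radii. It is affine near a point exactly when the polynomial has no zero on that torus. Its gradient there is the winding vector, a lattice point of the Newton polytope. The zero-free tori with a given winding vector form a convex set. Also, the mean depends continuously on the coefficients [Bo].

**Lemma 2.2.** *(a) We have $\Pi\setminus\Delta=\bigsqcup C_m$. For $|I|=2$, the set $C_m\cap P_I^\circ$ is connected if $m\in A_I$ and empty otherwise.*

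*(b) There are $\kappa_m\in[\frac12,2]$ with the following property. Let $a_m(q)=\kappa_m|\hat s_m|$, and let $A(q)$ be the set of $m$ maximizing $a_m(q)$. For $q\in P_I^\circ$, the set $A(q)$ lies in $A_I$ and generates a cone of $\check\Sigma$. On $C_m$ it equals $\{m\}$.*

*(c) Let $\Gamma=\{q\in\Pi:|A(q)|\ge2\}\subset\Delta$, and let $\Delta'$ be the interior of $\Delta\setminus\Gamma$ in $\Pi$. Each point of $\Delta\setminus\overline{\Delta'}$ lies in the closures of both $C_m\cap P_I^\circ$ and $C_{m'}\cap P_I^\circ$, for some $m\ne m'$ and $|I|=2$.*

*Proof.* For $z\in O_q$, let $\psi(q)$ be the moment image of the point with homogeneous coordinates $w$. Then $U_m=\psi^{-1}(U_m^{\rm hol})$, where $U_m^{\rm hol}$ is defined using $F$ and $s_m$. Define $\psi_u$ likewise from $\chi_u$.

On $P_I^\circ$, and in logarithmic coordinates on the target, $\psi_u$ is the gradient of $\sum_{j\notin I}\int_0^{\ell_j}\log h_u$. For $u>0$ this function is strictly convex, with gradient blowing up at the boundary. Hence $\psi_u$ is a homeomorphism of each face, and $\psi_u\to\psi$ uniformly as $u\to0$.

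Let $I_\epsilon=\{j:\ell_j(q)\le\epsilon\}$. By *sliding* $q$ we mean moving it slightly with the $\ell_j$, $j\in I_\epsilon$, fixed. The same gradient formula shows that $\psi(q)$ then moves through an open subset of $P^\circ_{I_\epsilon}$.

(a) The first assertion follows from the facts above, applied to $F$ on $D^\circ_{I_\epsilon}$. If $m\notin A_I$, then $\hat s_m$ vanishes over $P_I$. If $m\in A_I$, the facts show that $U_m^{\rm hol}\cap P_I^\circ$ is connected, and hence so is $U_m^{\rm hol}\cap P_I$.

Given $q,q'\in C_m\cap P_I$, join $\psi_u(q)$ to $\psi_u(q')$ inside a compact subset of $U_m^{\rm hol}\cap P_I$ independent of small $u$. For small $u$, the preimage of this path under $\psi_u$ lies in $C_m$. So $C_m\cap P_I$ is connected and open in $P_I$, and its intersection with $P_I^\circ$ is connected too.

(b) Consider $F$ on $(\mathbb C^*)^r$. Where its winding vector is that of $s_m$, the Ronkin function equals $\log(\kappa_m|s_m|)$ for a constant $\kappa_m$. Lemma 2.1(c) shows that this region is nonempty and that $\kappa_m\in[\frac12,2]$. Now Lemma 2.1(a) gives the claim about cones.

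If $q\in C_m$, all tori with positive radii near $(|w_i|)_i$ lie in that region. Convexity gives $\kappa_m|s_m|\ge\kappa_{m'}|s_{m'}|$ for all these radii. For $m'\neq m$ the inequality is strict at $w$, since the ratio either vanishes there or is a nonconstant monomial in the nonzero radii.

(c) Since $A(q)$ is affinely independent, sliding can make any one of its elements the unique maximizer. So $\Gamma$ is nowhere dense in $\Pi$, and the chambers are dense near any $q\in\Delta\setminus\overline{\Delta'}$.

Suppose such a $q$ had $A(q)=\{m\}$. By continuity, the mean of $\log|\hat F|$ would equal $\log a_m$ near $q$ in $\Pi$. By sliding, the Ronkin function on $D^\circ_{I_\epsilon}$ would be affine near $\psi(q)$, contradicting $q\in\Delta$. Thus $\Delta=\Gamma$ outside $\overline{\Delta'}$, and $q$ can be slid into two different chambers. As chambers are open in $\Pi$, the claim follows. ∎

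### 2.3 The flow

Around each gate fix a small open ball in $P$ on which its type dominates, for all $\chi_u$. Let $\mathcal N$ be a compact neighborhood of $\mathcal G$ in $P$ that meets $\Pi$ only inside these balls. Obtain $U_m'$ from $U_m$ by removing the points of $\mathcal N$ outside the balls. It is open and contains $C_m$.

Choose smooth functions $\rho_{m,t}:P\to[0,1]$, smooth in $t>0$ and compactly supported in $U_m'$, that equal $1$ on any given compact subset of $U_m'$ for all small $t$. Put
$$g_t=\sum_m(\rho_{m,t}\circ\mu)\log(\hat F/\hat s_m),$$
using the branches that are real on the positive real locus. By slowing the dependence on $t$ we arrange two things:

- $|\hat F|\ge1/|\log t|$ on the support of $g_t$.
- Each $C^k$ norm of $\rho_{m,t}$, $g_t$, $e^{\pm g_t}$, and of their images under $t\partial_t$, is at most $t^{-o(1)}$.

Define
$$X_t=\{s_0=te^{-g_t}\hat F\}.$$
Replacing $g_t$ by $(1-u)g_t$, and afterwards $\chi$ by $\chi_u$, deforms $X_t$ to the complex hypersurface $\{s_0=tF\}$. We call this the *straightening*.

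**Lemma 2.3.** *For small $t$, all hypersurfaces in the straightening are smooth and symplectic.*

*Proof.* Let $G=s_0-te^{-g}\hat F$ be one of the equations, viewed in $\mathbb C^r$. The Poisson bracket of its real and imaginary parts is $\sum\mathcal J_i$, where $\mathcal J_i=|\partial_{z_i}G|^2-|\partial_{\bar z_i}G|^2$. Along $G=0$ their Hamiltonian vector fields descend to $V$. It therefore suffices to prove
$$\textstyle\sum_i\mathcal J_i\ge c_1|dG|^2>0\quad\text{on }G=0, \tag{2.2}$$
with $c_1$ independent of $t$. Note that $\min|z_i|\le t^{1/r-o(1)}$ on $G=0$.

Suppose $|\hat F|\ge1/(2|\log t|)$. Then $|ds_0|\ge|s_0|/\min|z_i|\ge t^{1-1/r+o(1)}$, while $|d(te^{-g}\hat F)|\le t^{1-o(1)}$. So $dG=ds_0+o(|ds_0|)$, which gives (2.2).

Otherwise $g=0$ near the point. If $\ell_i<\epsilon$, then $G$ is holomorphic in $z_i$ and $\mathcal J_i=|\partial_{z_i}G|^2$. If $\ell_i\ge\epsilon$, then $\partial_{z_i}s_0=t\hat F/z_i=o(t)$. The derivatives of $G$ in $z_i$ are then $O(t)$, and
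$$\mathcal J_i=t^2\big(h_uh_u'(\ell_i)\,|\partial_iF(w)|^2+o(1)\big).$$
Now (2.1) gives (2.2). ∎

Let $\xi_t$ be the vector field that is $\omega$-orthogonal to $X_t$ and satisfies $dG(\xi_t)=-\partial_tG$. Its flow identifies the $X_t$ symplectically. The same construction along the straightening identifies them with $X$.

On $X_t$ we have $|dG|\ge c_2|ds_0|$. This is clear in the first case above. In the second case it holds because $\hat F$ does not depend on the smallest coordinate. Since $\partial_tG=-(1-t\partial_tg_t)s_0/t$, we obtain from (2.2)
$$|\xi_t|\le t^{-1-o(1)}\min|z_i|\le t^{-1+1/r-o(1)} .$$
So the flow converges uniformly as $t\to0$ to a continuous map $\Phi:X_t\to D$, with
$$\operatorname{dist}(z,\Phi(z))\le t^{1/2r}\quad\text{for small }t. \tag{2.3}$$
We set $\pi=\mu\circ\Phi$ and $L_q=\pi^{-1}(q)$. Up to isomorphism, $(X_t,\pi)$ does not depend on $t$.

**Proposition 2.4.** *The map $\pi:X\to B$ is a Lagrangian fibration with singular locus $\Delta$. Its smooth fibers are graded and are preserved by complex conjugation, which acts by $-1$ on their first homology. Up to constants, the integral affine functions are the $\langle q,v\rangle$, with $v\in N$ on an open facet and $v\in N\cap m^\perp$ near $C_m$.*

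*Proof.* Because $\xi_t$ is $\omega$-orthogonal to $X_t$, the flow preserves the periods of $\vartheta$. It also preserves the Hamiltonian of any circle in $\mathbb T$ that leaves the hypersurfaces invariant near the trajectory. By (2.3), we may study the fibers near a given $q$ for small $t$, in a small neighborhood of $O_q$.

*Step 1: the fibers over $B_0$.* Over compact subsets of $D_i^\circ$, the hypersurface $X_t$ is a graph, and the flow converges in $C^\infty$. So $\Phi$ is a symplectomorphism over $D_i^\circ$.

Near $q\in C_m$ the equation is $s_0=t\hat s_m$. The kernel of the character $m$ of $\mathbb T$ acts freely on this hypersurface. Let $\mathrm{pr}_m:M_{\mathbb R}\to M_{\mathbb R}/\mathbb Rm$ be the projection. It is a chart of $B$ near $q$, since $\langle m,v_i\rangle=-1$ for each facet through $q$. The conservation law shows that $\mathrm{pr}_m\circ\pi$ is the moment map $\mathrm{pr}_m\circ\mu$. Its fibers are single orbits, because those over the open facets are connected. This proves smoothness over $B_0$ and gives the affine functions.

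The construction commutes with conjugation. For $q\in P_i^\circ$, the straightened torus converges smoothly to $O_q$, and the residue volume form converges to the invariant form on $D_i^\circ$. So $L_q$ is graded and conjugation acts on $H_1(L_q)$ by $-1$. Both properties extend over $B_0$, which is connected.

*Step 2: $\Phi^{-1}(z_*)=\{z_*\}$ for $z_*\in Z$.* Points of $Z$ are stationary. Suppose another trajectory converges to $z_*$. Along it $0<|\hat F|\le Ct^{1/2r}$ by (2.3), so eventually $g_t=0$ nearby. Write $\log(s_0/\hat F)=\mathsf a+\sqrt{-1}\,\mathsf b$. By (2.2), $\xi_t$ is a positive multiple of
$$\textstyle\sum_i(\partial_{\theta_i}\mathsf b\;\partial_{\ell_i}-\partial_{\ell_i}\mathsf b\;\partial_{\theta_i}).$$
Put $\alpha_i=w_i\partial_iF(w)/F(w)$. The derivative of $\log|\hat F|$ along this field is
$$\sum_{\ell_i>\epsilon}\frac{h'(\ell_i)}{h(\ell_i)}\big(\operatorname{Re}\alpha_i-|\alpha_i|^2\big)\le\frac{C}{|\hat F|}-\frac{c_3}{|\hat F|^2}<0,$$
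by (2.1). So $|\hat F|$ increases as $t$ decreases, a contradiction.

*Step 3: the remaining points.* Let $z_*\in D_I^\circ\setminus Z$ with $k=|I|\ge2$. Take toric Darboux coordinates $(z_I,y)$ near $z_*$. Because of the cut-off $\chi$, the equation is
$$\textstyle\prod_{i\in I}z_i=t\exp\gamma_t(\ell_I,y),$$
where $\gamma_t$ obeys the same bounds as $g_t$. It is invariant under the torus $T^{k-1}$ generated by the differences $\ell_i-\ell_j$, $i,j\in I$. Hence the trajectories ending on $D_I^\circ$ are exactly those on which these $\ell_i$ are all equal.

On that locus the common value is a function $\ell(t,y)$, of size $t^{2/k-o(1)}$ in every $C^j$ norm in $y$. The locus is a principal $T^{k-1}$-bundle over the $y$-space, and $\omega$ restricts to $\omega_y+d\ell\wedge d\operatorname{Im}\gamma_t$.

The real and imaginary parts of the logarithm of the equation have Poisson bracket $k/2\ell+O(t^{-o(1)})$. The $y$-components of their Hamiltonian fields come only from $\gamma_t$. So $dy/dt$ has size $t^{-1+2/k-o(1)}$ in every $C^j$ norm, which is integrable. It follows that $\Phi^{-1}(D_I^\circ\setminus Z)$ is a submanifold, and that $\Phi$ restricts to a smooth $T^{k-1}$-bundle on it with $\Phi^*\omega=\omega$.

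For $q\in P_I^\circ$, the set $\Phi^{-1}(O_q\setminus Z)$ is therefore a Lagrangian submanifold. It is dense in $L_q$ by Step 2 and compactness, since $O_q\setminus Z$ is dense in $O_q$.

*Step 4: $\pi$ is singular over $\Delta$.* Let $q\in\Delta\cap P_I^\circ$ and let $i\ne j$ lie in $I$. Near $L_q$, the smooth function $\ell_i-\ell_j$ is constant on the fibers. If $\pi$ were a smooth bundle there, its critical set would be a union of fibers. But this set is the fixed locus $\{z_i=z_j=0\}$, which meets $L_q$ in the nonempty proper subset $O_q\cap Z$. ∎

## 3 B side: the analytic fibration

Fix any $c_i$ with $\mathsf v(c_i)=\lambda_i$, and write $Y=Y_c$. Let $\overline M_{\mathbb R}$ be the tropical toric variety of $\check\Sigma$. The image of $\mathrm{trop}:Y^{\rm an}\to\overline M_{\mathbb R}$ is the closure of the locus where $\min(0,\ell_1,\dots,\ell_r)$ is attained twice; see [Pa].

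### 3.1 Definition of $f^\flat$

Consider the compact space
$$\Xi=\{(q,b)\in B\times[0,\infty]^A:\ \operatorname{supp}b\subset A(q),\ \text{ and } b=0\text{ unless }q\in\Pi\}$$
and the continuous map $\Theta:\Xi\to\overline M_{\mathbb R}$, $\Theta(q,b)=q+\sum b_mm$. Write $|b|=\sum b_m$.

**Lemma 3.1.** *The map $\Theta$ is a homeomorphism onto $\mathrm{trop}(Y^{\rm an})$.*

*Proof.* For finite $b$, put $k_i=\sum b_me_i(m)\ge0$ and $\bar q=q+\sum b_mm$. Then
$$\ell_i(q)+k_i=\ell_i(\bar q)+|b|. \tag{3.1}$$
If $(q,b)\in\Xi$ and $q\in P_I^\circ$, the left side vanishes for $i\in I$. So $|b|=-\min\ell_i(\bar q)$, and $\bar q$ lies on the tropical hypersurface.

*Injectivity.* Suppose $(q,b)$ and $(q',b')$ have the same image. Their infinite entries are in the same places, and can be replaced by finite ones without losing the equality. So assume both are finite. Then $|b|=|b'|$, and the definition of $A(q)$ gives
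$$\prod a_m(q)^{b_m}\ge\prod a_m(q)^{b_m'},$$
with positive left side. Multiply this by the analogous inequality at $q'$. With $h_i=h(\ell_i(q))$ and $\tilde h_i=h(\ell_i(q'))$, we get
$$\prod h_i^{k_i}\tilde h_i^{k_i'}\ge\prod h_i^{k_i'}\tilde h_i^{k_i},$$
again with positive left side. If $k_i>k_i'$, then $0<h_i<\tilde h_i$ by (3.1), so the $i$-th factor is strictly smaller on the left. The same holds if $k_i<k_i'$. Hence $k=k'$ and $q=q'$. Finally $b=b'$, since $A(q)$ is linearly independent.

*Surjectivity.* By compactness it suffices to reach each finite point $\bar q$ at which $\min\ell_i=-s<0$ is attained twice. As $-K_V$ is nef, $\bar q\in P+sQ$. So the set of $b\ge0$ with $|b|=s$ and $q:=\bar q-\sum b_mm\in P$ is nonempty and compact. By (3.1), each such $q$ lies in $\Pi$. For $u>0$, maximize on this set the function
$$\sum_mb_m\big(\log\kappa_m-R\nu(m)\big)-\sum_i\int_0^{\ell_i(q)}\log h_u .$$
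Let $a_m^u$ be defined with $h_u$ in place of $h$. Suppose that $b_m>0$ and $a^u_{m'}(q)>a^u_m(q)$ at a maximum. Then $e_i(m')=0$ whenever $\ell_i(q)=0$, so we may move mass from $m$ to $m'$. This increases the function at the rate $\log(a^u_{m'}/a^u_m)\in(0,\infty]$, a contradiction. So $b$ is supported on the maximizers of $a_m^u(q)$. A limit point as $u\to0$ lies in $\Xi$ and maps to $\bar q$. ∎

For $y\in Y^{\rm an}$ write $\Theta^{-1}(\mathrm{trop}\,y)=(q,b)$, and define $f^\flat(y)=q$.

**Lemma 3.2.** *Let $q_0\in B_0\cap P_I^\circ$ and $m\in A_I$, with $q_0\in C_m$ if $|I|\ge2$. For a small neighborhood $U$ of $q_0$ in $B$,*
$$(f^\flat)^{-1}(U)=Y^{\rm an}\cap\mathrm{trop}^{-1}(U+[0,\infty]m).$$
*The monomials $x^v$, $v\in m^\perp$, map this space isomorphically onto $\mathrm{trop}^{-1}(\mathrm{pr}_mU)$, compatibly with $f^\flat$.*

*Proof.* Fix $i_0\in I$ and put $\zeta=x^{-v_{i_0}}$ and $v_j'=v_j+\langle m,v_j\rangle v_{i_0}\in m^\perp$. In the toric chart of the ray $m$, the equation of $Y$ is
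$$\zeta=\sum_jc_j\,x^{v_j'}\zeta^{e_j(m)} . \tag{3.2}$$
Over $\mathrm{pr}_m(q)$, the ray $q+[0,\infty]m$ corresponds to the disk $\mathsf v(\zeta)\ge-\langle q,v_{i_0}\rangle$. On this disk the $j$-th term has valuation at least $\ell_j(q)-\langle q,v_{i_0}\rangle$. The terms involving $\zeta$ have $j\notin I$, and so $\ell_j(q)>0$.

Thus the right side of (3.2) is a contraction of the disk. It has a unique fixed point, which is a simple root and is analytic in the $x^v$, $v\in m^\perp$. If $q\in P_i^\circ$, the $i$-th term dominates, so the solution tropicalizes to $q$ itself. If $q\in U\cap\Pi$, then $A(q)=\{m\}$. In both cases $f^\flat$ takes the value $q$ on the solution. The reverse inclusion holds by the definition of $f^\flat$. ∎

### 3.2 Definition of $f$

On the affine span of each $P_I$ with $|I|=2$, choose a smooth vector field that is nonzero exactly on $\Delta'\cap P_I^\circ$. Their flows define a continuous flow $\phi_s$ of $\Pi$. Put
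$$f(y)=\phi_{\min(1,|b|)}(q),$$
which is to be read as $q$ when $b=0$.

**Proposition 3.3.** *The map $f:Y^{\rm an}\to B$ is a tropically continuous surjection, and it agrees with $f^\flat$ over $B_0$. The pair $(\pi,f)$ satisfies (i) and (ii).*

*Proof.* Continuity and surjectivity follow from Lemma 3.1. Let $A_\infty$ be the set of infinite entries of $b$ at a given point. Near this point, $f$ is unchanged if the $b_m$ with $m\in A_\infty$ are set equal to $\infty$. So $f$ is a continuous function of the valuations of the invertible functions $x^v$, $v\in A_\infty^\perp$.

The flow is supported in $\Delta$, so $f$ and $f^\flat$ agree over $B_0$. Lemma 3.2 and Proposition 2.4 then give smoothness over $B_0$ and condition (ii).

Let $q\in\Delta'\cap P_I^\circ$ with $|I|=2$ and $A(q)=\{m\}$. The $x^v$ with $v\in m^\perp$ are invertible near $f^{-1}(q)$. On this fiber they take all the valuations $\langle\phi_{-s}(q),v\rangle$, $0\le s\le1$. For some $v$ these are not constant, which is impossible in an affinoid torus fibration. So $f$ is singular on $\overline{\Delta'}$.

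For $q\in\Delta\setminus\overline{\Delta'}$, take $m,m'$ and $I=\{i,j\}$ from Lemma 2.2(c). Choose $v\in m^\perp$ with $\langle m',v\rangle\ne0$. The affine function $\langle\cdot,v\rangle$ on $P_i^\circ$ continues to $P_j^\circ$ as $\langle\cdot,v\rangle$ through $C_m$, and as $\langle\cdot,v\rangle+\langle m',v\rangle\ell_i$ through $C_{m'}$. So there is nontrivial monodromy arbitrarily near $q$, and $f$ is singular at $q$. ∎

## 4 Family Floer mirror construction: a review

We recall the construction of [Y2], summarized in [Y1, §4]. It rests on the virtual techniques of [Fu, FOOO1, FOOO2].

Take a symplectic manifold that is closed or convex at infinity, a tame almost complex structure, and a smooth Lagrangian torus fibration of an open subset. Assume that no fiber bounds a stable holomorphic disk of negative Maslov index. Fibers carry the translation-invariant spin structure, and $E(\beta)$ is area divided by $2\pi$.

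**(F1) Charts.** Perturbation data give an $A_\infty$ algebra on the de Rham complex of a fiber $L_q$. A metric gives a minimal model $\mathfrak m$ on $H^*(L_q)$, with mutually inverse homotopy equivalences $\mathfrak i$ and $\mathfrak p$, into and out of the de Rham complex. All of these satisfy the divisor axiom. The series
$$\textstyle\sum_\beta T^{E(\beta)}\mathsf y^{\partial\beta}\,\mathfrak m_{0,\beta}$$
has an $H^0$-component $W$ and an $H^2$-component, the *obstruction*. Suppose the obstruction vanishes. Then the functions in the chart centered at $q$ are the Laurent series in $\mathsf y^\gamma$, $\gamma\in H_1(L_q)$, that converge near $q$. The valuation of $\mathsf y^\gamma$ over $q'$ is the flux of $\gamma$ from $q$ to $q'$. By the reverse isoperimetric inequality, $T^{E(\beta)}\mathsf y^{\partial\beta}$ has valuation at least $E(\beta)/2$ on a fixed neighborhood of $q$, for all holomorphic $\beta$.

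**(F2) Gluing.** Two charts with nearby or equal centers are compared by Fukaya's trick and a pseudo-isotopy, which yields a homotopy equivalence $\mathfrak C$. Up to rescaling by the flux, the gluing map is the substitution
$$\mathsf y^\gamma\mapsto\mathsf y^\gamma\exp\Big\langle\gamma,\sum_\beta T^{E(\beta)}\mathsf y^{\partial\beta}\,\mathfrak f_{0,\beta}\Big\rangle \tag{4.1}$$
attached to $\mathfrak f=\mathfrak p'\circ\mathfrak C\circ\mathfrak i$. Only classes of Maslov index zero contribute. The gluing maps do not depend on the comparison chosen, satisfy the cocycle condition, and preserve $W$.

**(F3) Homotopy invariance.** By the divisor axiom, at the points $\mathsf y=e^b$ with $b\in H^1(L_q;\Lambda_+)$ the map (4.1) is the push-forward of bounding cochains by $\mathfrak f$. Homotopic morphisms induce the same map on gauge equivalence classes [FOOO1, §4.3]. In the minimal model gauge equivalence is trivial, since $H^0$ is spanned by the unit. A Laurent series is determined by its values at these points.

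**(F4) Unobstructedness.** The obstruction of a Maslov zero torus vanishes if an anti-symplectic involution preserves the torus and acts by $-1$ on $H^1$. This is due to Solomon [So]; see [Y3, §1.2] for this form.

By Proposition 2.4, the dual $\pi_0^\vee:X_0^\vee\to B_0$ is therefore defined. Let $\mathcal O$ be the direct image of its structure sheaf.

For a series $H$ in a chart, let $\mathsf v_q(H)$ be the least valuation of its terms over $q$. This is also the minimum of $\mathsf v(H)$ on the fiber. It is independent of the chart, and is locally concave and piecewise affine in $q$. It is affine near $q$ exactly when one term dominates at $q$, that is, when $H$ is a unit near $q$. Substitutions of the form (4.1) preserve dominant terms.

## 5 Coordinates from the universal hypersurface

The goal of this section is the following statement. It is all the Floer-theoretic information that we need.

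**Theorem 5.1.** *There are a neighborhood $K$ of $\mathcal G$ in $B_0$, with each $K\cap P_i^\circ$ connected, and a homomorphism $v\mapsto x^v$ from $N$ to $\mathcal O(K\setminus\Pi)^\times$, such that:*

*(a) $\mathsf v_q(x^v)=\langle q,v\rangle$, and the dominant term of $x^{v_i}$ over $P_i^\circ$ is $\pm T^{-\lambda_i}$;*

*(b) near a gate of type $m$, the function $x^v$ extends across $\Pi$ whenever $\langle m,v\rangle\ge0$.*

### 5.1 Lagrangian tori in the total space

Let $A^+=A\sqcup A'$, where $A'$ is a basis of $M$. For small $t>0$ put
$$\mathcal X=\{(z,\tau)\in V\times\mathbb C^{A^+}:\ s_0=tF_\tau\},\qquad p(z,\tau)=\tau .$$
The variables indexed by $A'$ do not occur in the equation. They are used in §5.4.

The $s_m$ have no common zero, so $\mathcal X$ is smooth, and its canonical bundle is trivial by adjunction. The map $p$ is proper. The complexification of $\mathbb T$ acts on $\mathcal X$ by
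$$g\cdot(z,\tau_m,\tau_a)=(gz,\ m(g)^{-1}\tau_m,\ \tau_a),\qquad m\in A,\ a\in A'.$$
Let $S\subset\mathbb C^{A^+}$ be the unit torus and $\mathcal A$ a thin polyannulus around it. The proof of Lemma 2.3 applies to $F_\tau$, so $p$ is a submersion over $\mathcal A$.

Over $\mathcal N$ we can repeat §2.3 for every $\tau\in\mathcal A$. Indeed, $g_t$ is supported there in the balls around the gates, where we use the principal branch of $\log(\hat F_\tau/\tau_m\hat s_m)$.

The straightening has speed at most $t^{1-o(1)}/|dG|$, and this tends to zero over $\mathcal N$. In the balls we are in the first case of Lemma 2.3, and elsewhere $|ds_0|$ is bounded below. Over compact subsets of $D_i^\circ$ the straightening is small in $C^\infty$.

We obtain a neighborhood $K$ of $\mathcal G$, independent of $t$, and Lagrangian tori $L_{q,\tau}\subset p^{-1}(\tau)$ for $(q,\tau)\in K\times\mathcal A$. They smoothly fiber an open subset of $\mathcal X$. Put $\tilde L_q=\bigcup_{\tau\in S}L_{q,\tau}$. These tori have the following properties.

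**(L1)** We have $L_{q,1}=L_q$. The family is independent of the $\tau_a$ with $a\in A'$, and is equivariant under $\mathbb T$ and conjugation.

**(L2)** The torus $L_{q,\tau}$ lies close to $O_q$, and the periods of $\vartheta$ on it do not depend on $\tau$. As $t\to0$, the torus $\tilde L_q$ converges smoothly to $O_q\times S$, uniformly on compact subsets of $K\setminus\Pi$.

**(L3)** Near a gate of type $m$, the torus $\tilde L_q$ lies over the open orbit of $V$, and inclusion identifies
$$H_1(\tilde L_q)=\{(v,d)\in N\oplus\mathbb Z^{A^+}:\ \langle m,v\rangle+d_m=0\}.$$

For (L3), note that the equation before straightening is $s_0=t\tau_m\hat s_m$, and that $s_0\ne0$ throughout the straightening.

**Lemma 5.2.** *After shrinking $K$ and $\mathcal A$ slightly, there is a symplectic form $\Omega=\omega+d\eta+Cp^*\omega_{\rm std}$ on $\mathcal X$ with the following properties. The $1$-form $\eta$ has compact support and vanishes on $\ker dp$. The form $\Omega$ tames the complex structure and changes sign under conjugation. The tori $\tilde L_q$, and their analogues over the other concentric tori in $\mathcal A$, are Lagrangian.*

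*Proof.* On each of these tori, $\vartheta$ is closed along the fibers of $p$, with constant periods by (L2). So there is a closed form on the torus with the same restriction to the fibers. Its difference from $\vartheta$ has the shape $\eta=\sum H_a\,d\arg\tau_a$, and $d\eta=-\omega$ on the torus. Locally in $q$, the $H_a$ can be chosen smoothly in all parameters.

Patch them by a partition of unity in $q$, cut off, and take the part that is anti-invariant under conjugation. The form $d\eta$ vanishes on pairs of vertical vectors. So $\Omega$ is taming for large $C$, by Thurston's argument. ∎

Divide the volume form of $\mathcal X$ by $\prod\tau_a$. By (L2) and connectedness, our tori are graded for the resulting form. Hence a class $\beta$ has Maslov index $2\sum_ad_a$ [Au, Lemma 3.1], where
$$d=p_*\partial\beta\in\mathbb Z^{A^+}$$
is its *degree*. A stable holomorphic disk has all $d_a\ge0$, and if $d=0$ it lies in a fiber of $p$. The maximum principle provides compactness. We apply (F4) in $p^{-1}(\mathcal A)$, where all disks of Maslov index zero lie. Thus §4 applies to $\mathcal X$.

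We use only charts centered at the $\tilde L_q$. We perform Fukaya's trick with diffeomorphisms commuting with $p$, and use almost complex structures close to the given one for which $p$ is holomorphic.

Give $\mathsf y^\gamma$ the degree $p_*\gamma$. The gluing maps preserve degrees, so the series of degree $d$ form a sheaf $\mathcal L_d$ on $K$, and $\mathcal L=\bigoplus\mathcal L_d$ is a sheaf of graded algebras. The potential splits into global sections:
$$W=\sum_{a\in A^+}W_a,\qquad W_a\in\mathcal L_{\mathbf 1_a}(K),$$
where $\mathbf 1_a$ is the $a$-th basis vector.

### 5.2 Restriction to a fiber

**Lemma 5.3.** *There is an isomorphism of sheaves of algebras $\mathcal O|_K\cong\mathcal L_0$ that preserves dominant terms.*

*Proof.* Let $\iota:L_q\to\tilde L_q$ be the inclusion. We consider only classes of Maslov index zero, and group together those with equal energy and boundary.

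A disk $\varphi$ in such a class lies in a fiber of $p$. Its linearized operator preserves $\varphi^*\ker dp$. On the quotient it is $\bar\partial$ on a trivial bundle pair, which is surjective with kernel the tangent space of $S$. We may therefore choose the obstruction spaces to consist of forms with values in $\ker dp$, and to cover the cokernel of the vertical operator. We transport them by a connection preserving $\ker dp$.

If $\bar\partial\varphi$ lies in such a space, then $p\circ\varphi$ is holomorphic of degree zero, and hence constant. So each Kuranishi chart submerses to $S$ by the common value of the maps $p\circ\mathrm{ev}_j$. The fibers over $1\in S$ are Kuranishi charts for the disks of $(X,L_q)$, compatibly with boundaries and forgetful maps.

The perturbations make $\mathrm{ev}_0$ a submersion to $\tilde L_q$. They therefore restrict to perturbations of these fibers for which $\mathrm{ev}_0$ is a submersion to $L_q$. Over a point of $L_q$, the two evaluation maps have the same fiber. The orientations agree, because the trivial summand contributes nothing once a boundary point is fixed. For these choices the de Rham operations satisfy
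$$\iota^*\circ\mathfrak m^{\tilde L_q}_{k,\beta}=\mathfrak m^{L_q}_{k,\beta}\circ(\iota^*)^{\otimes k}.$$
The same construction with an additional parameter shows that $\iota^*$ intertwines pseudo-isotopies, so that $\iota^*\circ\tilde{\mathfrak C}=\mathfrak C\circ\iota^*$. These identities persist in the limit over energy cut-offs, which is taken by integrating pseudo-isotopies. By (F2), we are free to use these choices on both sides.

The morphism $\mathfrak r=\mathfrak p\circ\iota^*\circ\tilde{\mathfrak i}$ satisfies the divisor axiom. Formula (4.1) for $\mathfrak r$, with $\gamma\in H_1(L_q)=\ker p_*$, defines a map $\mathcal O\to\mathcal L_0$ near $q$. By (F1) it converges and multiplies each monomial by $1$ plus a series of positive valuation. So it is an isomorphism preserving dominant terms.

For two charts, both $\mathfrak r'\circ\tilde{\mathfrak f}$ and $\mathfrak f\circ\mathfrak r$ are homotopic to $\mathfrak p'\circ\mathfrak C\circ\iota^*\circ\tilde{\mathfrak i}$. By (F3), the local isomorphisms commute with gluing. ∎

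### 5.3 Leading terms of the superpotential

**Lemma 5.4.** *Fix a compact subset of $K\cap P_i^\circ$. For small $t$, each $W_a$ is a unit over it. Its dominant term is $\pm T^{E(\beta_{a,i})}\mathsf y^{\partial\beta_{a,i}}$, where $\beta_{a,i}$ is a small deformation of the $a$-th coordinate disk over a point of $O_q$.*

*Proof.* Near $O_q$ and over bounded sets of $\tau$, the pair $(\mathcal X,\tilde L_q)$ converges smoothly to $(D_i^\circ\times\mathbb C^{A^+},O_q\times S)$. In the limit the $a$-th coordinate disks are regular, and their boundaries sweep the torus once. So they persist for small $t$ with the same properties.

We claim that for small $t$ they are the only stable disks $\varphi$ of degree $\mathbf 1_a$ with $E(\varphi)\le E(\beta_{a,i})$. By (L2), the construction of Lemma 5.2 gives a form $\eta'=\sum H_a'\,d\arg\tau_a$ on $\tilde L_q$ with $d\eta'=-\omega$ and $H_a'\to0$. The form $\eta-\eta'$ is closed and vanishes on the fibers of $p$, so its periods depend only on the degree. Hence
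$$2\pi E(\varphi)=\int\varphi^*\omega+\int_{\partial\varphi}\eta'+\text{const}.$$
The middle term tends to zero uniformly, because $p\circ\partial\varphi$ runs once, monotonically, around one circle. Comparison with the coordinate disks gives $\int\varphi^*\omega\to0$.

By the monotonicity lemma in $V$, the disks $\varphi$ stay over a small neighborhood of $O_q$. Any Gromov limit of them has constant projection to $V$, and so is a coordinate disk. Regularity proves the claim.

Every other contribution to $W_a$, including the trees in the minimal model, has strictly larger energy. ∎

**Lemma 5.5.** *After shrinking $K$, the following holds for small $t$. The section $W_a$ is a unit on all of $K$, except along $\Pi$ near gates of type $a$. Over $K\cap P_i^\circ$ its dominant term is that of Lemma 5.4. In particular, $W_a$ is a unit on $K$ for $a\in A'$.*

*Proof.* Let $U\subset K$ be a small affine ball around a gate of type $m$ in $P_I^\circ$, and fix $i_0\in I$. The class $\partial\beta_{a,i}$ has degree $\mathbf 1_a$ and maps to zero in $H_1(O_q)=N/\mathbb Zv_i$. By (L3),
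$$\partial\beta_{a,i}=(\delta_{am}v_i,\mathbf 1_a).$$
These disks lie where $\Omega$ has a primitive whose restriction to the fibers of $p$ is $\vartheta$. Periods of this primitive extend $E(\beta_{a,i})$ to all of $U$, and
$$E(\beta_{a,i})-E(\beta_{a,i_0})=\delta_{am}(\ell_i-\ell_{i_0}).$$

The function $\mathsf g_t(q)=\mathsf v_q(W_a)-E(\beta_{a,i_0})$ is concave on $U$, with integral slopes. By Lemma 5.4, on any compact subset of $U\setminus\Pi$ it eventually equals
$$\mathsf g=\delta_{am}\min_{i\in I}(\ell_i-\ell_{i_0}).$$
Concave functions converging on a dense set converge locally uniformly, and their slopes on compact sets accumulate only at supergradients of the limit [Ro, Theorems 10.8 and 24.5].

The supergradients of $\mathsf g$ lie in a point or a unimodular simplex, whose only lattice points are its vertices. So for small $t$, every slope of $\mathsf g_t$ on the ball $\frac12U$ is a slope of $\mathsf g$. A concave function has only one supporting affine function of a given slope. Hence $\mathsf g_t=\mathsf g$ on $\frac12U$, which proves the assertion there.

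Shrink $K$ to the union of these smaller balls and a thin neighborhood of the rest of $\mathcal G$, to which Lemma 5.4 applies. ∎

### 5.4 The torus symmetry

*Proof of Theorem 5.1.* Fix $t$ and $K$ as in Lemma 5.5. For $\tau$ with nonzero entries, define $g(\tau)$ in the complexification of $\mathbb T$ by $a(g(\tau))=\tau_a^{-1}$ for $a\in A'$. The map
$$\sigma(z,\tau)=g(\tau)\cdot(z,\tau)$$
is a biholomorphism of $p^{-1}((\mathbb C^*)^{A^+})$ covering a monomial automorphism of the base. By (L1) it preserves each $\tilde L_q$. Over $S$ it maps fibers to fibers by elements of $\mathbb T$, so it preserves the energies of disks of Maslov index zero.

Transporting all choices by $\sigma$ therefore gives a second atlas for $\mathcal L$, in which the series in (4.1) are transformed by $\sigma_*$. By (F2), this atlas is identified with the first by substitutions of the form (4.1).

It remains to compare fluxes. The class $\sigma_*\gamma-\gamma$ is the orbit class of a circle in $\mathbb T$, and depends only on the degree of $\gamma$. Its flux around a loop in $K$ is the $\Omega$-area of a torus swept by such orbits. This vanishes, because $[\Omega]=[\omega]$ and the action on $V$ is Hamiltonian. So the flux has a primitive $k_\gamma:K\to\mathbb R$, which we choose linearly in the degree. The maps
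$$\mathsf y^\gamma\mapsto T^{k_\gamma(q)}\mathsf y^{\sigma_*\gamma},$$
in the charts centered at the points $q$, now intertwine the two atlases. They define an automorphism $\sigma_*$ of the sheaf of algebras $\mathcal L$.

For $v\in N$ define
$$\mathsf u^v=\sigma_*\Big(\prod_{a\in A'}W_a^{-\langle a,v\rangle}\Big),\qquad x^v=\mathsf u^v\prod_{a\in A^+}W_a^{\langle a,v\rangle}.$$
The section $\mathsf u^v$ is a unit on $K$, of degree $(-\langle a,v\rangle)_{a\in A^+}$. Over $P_i^\circ$, its dominant exponent maps to the class of $v$ in $N/\mathbb Zv_i$. So $x^v$ has degree zero, and Lemma 5.3 makes it a unit of $\mathcal O(K\setminus\Pi)$. Lemma 5.5 gives (b).

Over $P_i^\circ$, the dominant term of $x^v$ is $\mathsf y^v$ times a sign and a power of $T$. So $\mathsf v_q(x^v)-\langle q,v\rangle$ is locally constant on $K\setminus\Pi$. It extends continuously to $K$, since all $\mathsf v_q(W_a)$ and $\mathsf v_q(\mathsf u^v)$ do. Hence it is a constant, additive in $v$. Rescaling by powers of $T$ gives (a). ∎

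## 6 T-duality matching

### 6.1 Extension of the coordinates

Call $n$ units a *frame* if their valuations are integral affine coordinates. A frame identifies an affinoid torus fibration with the standard one, since locally it differs from a chart by a monomial change of coordinates and factors close to $1$.

In a frame, a function over a connected open set is a single Laurent series, and this series converges over the convex hull of the set. This is the non-archimedean form of Bochner's tube theorem. To apply it on a whole facet we use a version of Cartan's lemma.

**Lemma 6.1.** *The fibration $\pi_0^\vee$ has a frame over every compact rational polytope $\mathsf R\subset P_i^\circ$ of dimension $n$.*

*Proof.* Fix affine coordinates on $P_i^\circ$. Frames with these valuations exist over small polytopes. So it suffices to merge frames $\mathsf y^\pm$ over two pieces $\mathsf R_\pm$, cut from $\mathsf R$ by opposite half-spaces that overlap in a slab. Let $\mathsf R_0=\mathsf R_+\cap\mathsf R_-$.

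After rescaling by constants, each $\log(\mathsf y_k^+/\mathsf y_k^-)$ has valuation at least some $\delta>0$ on $\mathsf R_0$. Expand it in $\mathsf y^+$. By convexity, a lower bound for an affine function on $\mathsf R_0$ also holds on $\mathsf R_+$ or on $\mathsf R_-$. Sorting the terms accordingly gives
$$\log(\mathsf y_k^+/\mathsf y_k^-)=H_k^+(\mathsf y^+)-H_k^-(\mathsf y^+),$$
where $H_k^\pm$ converges on $\mathsf R_\pm$ with valuation at least $\delta$. Replace $\mathsf y_k^\pm$ by $\mathsf y_k^\pm\exp(-H_k^\pm(\mathsf y^\pm))$. This doubles $\delta$. The iteration converges to frames that agree on $\mathsf R_0$. ∎

**Proposition 6.2.** *The $x^v$ extend multiplicatively to units over $B\setminus\Pi$ that satisfy Theorem 5.1(a). If $\langle m,v\rangle\ge0$, then $x^v$ extends across all of $C_m$.*

*Proof.* The connected set $K\cap P_i^\circ$ contains the open segments from the barycenter to the vertices of $P_i$. So its convex hull is $P_i^\circ$. Exhaust $P_i^\circ$ by polytopes $\mathsf R$, and expand $x^v$ in a frame over the component of $K\cap\operatorname{int}\mathsf R$ containing the barycenter. The convex hulls of these components exhaust $P_i^\circ$, so $x^v$ extends over the open facet. Multiplicativity persists by the identity theorem. Hence the extensions are units, with the same dominant terms.

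Let $\langle m,v\rangle\ge0$, $|I|=2$ and $m\in A_I$. Consider the set of points of $C_m\cap P_I^\circ$ across which $x^v$ extends. It is open and contains a gate. Take a small affine ball around one of its limit points in $C_m\cap P_I^\circ$. In this ball, $x^v$ is defined on both open half-balls and on an opening between them. This set is connected and its convex hull is the ball, so $x^v$ extends over the ball. By Lemma 2.2(a), $x^v$ extends across all of $C_m\cap P_I^\circ$.

Near any other point of $C_m$, the function is now defined outside a polyhedral subset of codimension two. It extends by the same argument. ∎

### 6.2 The equation of the mirror

**Proposition 6.3.** *There are $c_i\in\pm T^{\lambda_i}(1+\Lambda_+)$ such that $\sum c_ix^{v_i}=1$ over $B\setminus\Pi$.*

*Proof.* Put $\mathsf x_i=T^{\lambda_i}x^{v_i}$, which has valuation $\ell_i$. Choose a $\Lambda$-point $y_i$ over each $P_i^\circ$. Modulo $\Lambda_+$, the matrix $(\mathsf x_j(y_i))$ is diagonal with entries $\pm1$. So there are $b_j\in\pm1+\Lambda_+$ such that
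$$H=1-\sum b_j\mathsf x_j$$
vanishes at every $y_i$. We show that $H=0$.

Let $P_I$ be a vertex, with $A_I=\{m\}$, and fix $i_0\in I$. By Proposition 6.2, the functions $1/\mathsf x_{i_0}$ and $\mathsf x_j/\mathsf x_{i_0}$ are regular near the vertex. The ratios with $j\in I\setminus\{i_0\}$ form a frame. So near the vertex
$$H=\sum_kr_k\prod_{j\in I}\mathsf x_j^{k_j},\qquad \mathsf v_q(H)=\min_k\Big(\mathsf v(r_k)+\sum_{j\in I}k_j\ell_j(q)\Big),$$
where $k\in\mathbb Z^I$ and $\sum k_j=1$. The second formula extends $\mathsf v_q(H)$ continuously to a neighborhood of the vertex.

Suppose $H\ne0$. By the identity theorem, continued through the vertices, $\mathsf v_q(H)$ is finite on every open facet. It is concave there, so it is bounded below by the least of its values at the vertices. Let this least value be $\mathsf v_0$, attained at $P_I$, and choose $k$ with $\mathsf v(r_k)=\mathsf v_0$. Then
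$$\textstyle\sum_{j\in I}k_j\ell_j\ge0\quad\text{on } B \text{ near } P_I.$$
Along each edge through $P_I$, exactly one of these $\ell_j$ is nonzero. So all $k_j\ge0$, and $k$ is the $i$-th basis vector for some $i$.

It follows that $\mathsf v_q(H)\le\mathsf v_0+\ell_i=\mathsf v_0$ on $P_i^\circ$ near the vertex. A concave function that attains its minimum at an interior point is constant. So $H$ is a unit over $P_i^\circ$, which contradicts $H(y_i)=0$. We may therefore take $c_i=b_iT^{\lambda_i}$. ∎

### 6.3 The analytic isomorphism

*Proof of Theorem 1.1.* Take $c$ from Proposition 6.3, and let $f:Y_c^{\rm an}\to B$ be the map of §3.2. By Propositions 2.4 and 3.3, only (iii) remains.

Let $U$, $m$ and $i_0$ be as in Lemma 3.2 and its proof. The functions $x^v$ with $\langle m,v\rangle\ge0$ define a morphism from $(\pi_0^\vee)^{-1}(U)$ to the toric chart of the ray $m$. By Proposition 6.3 and the identity theorem, it satisfies (3.2). So it maps to $Y_c^{\rm an}$.

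At a point over $q\in U$ we have $\mathsf v(x^v)=\langle q,v\rangle$ for $v\in m^\perp$. By continuity from the open facets, we also have
$$\mathsf v(x^{-v_{i_0}})\ge\mathsf v_q(x^{-v_{i_0}})=-\langle q,v_{i_0}\rangle .$$
So the image point tropicalizes to $q+[0,\infty]m$, and by Lemma 3.2 it lies in $f^{-1}(q)$.

The composite
$$(\pi_0^\vee)^{-1}(U)\to f^{-1}(U)\cong\mathrm{trop}^{-1}(\mathrm{pr}_mU)$$
is given by a frame, and so is an isomorphism. These local isomorphisms agree on overlaps, because they are defined by the same functions $x^v$. They glue to an isomorphism $X_0^\vee\cong f^{-1}(B_0)$ over $B_0$. This is (iii). ∎
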